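\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\renewcommand{\Re}{{\rm Re}}
\renewcommand{\Im}{{\rm Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\H}{\mathbb{H}^2}
\newcommand{\lt}{{\mathcal L}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}
\title[Resonances and the Sarnak--Xue exponent]{Resonances of convex co-compact congruence surfaces and the Sarnak--Xue exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma\subset SL_2(\Z)$ be non-elementary and convex co-compact, with limit set of dimension $\delta$. We count the resonances of $\Gamma(q)\backslash\H$ in the whole half-plane $\Re(s)\ge\sigma>\delta/2$. For almost all primes $q$ there are $O(q^{6(1-\sigma/\delta)+\epsilon})$ of them when $\sigma\le2\delta/3$, which is the exponent of the Sarnak--Xue density hypothesis, and $O(q^{12(\delta-\sigma)/(4\delta-3\sigma)+\epsilon})$ when $\sigma\ge2\delta/3$. For these primes, the groups $\Gamma_1(q)$ satisfy the density hypothesis for every $\sigma>\delta/2$. No assumption is made on $\delta$.
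\end{abstract}

\tableofcontents

\section{Introduction and results}

Let $\Gamma$ be a non-elementary convex co-compact subgroup of $PSL_2(\Z)$, torsion free and of infinite index. It is a free group, and we fix a lift of it to $SL_2(\Z)$. Write $\delta\in(0,1)$ for the dimension of its limit set $\Lambda$, write $\Gamma(q)$ for the kernel of reduction mod $q$, and put
$$X=\Gamma\backslash\H,\qquad X_q=\Gamma(q)\backslash\H .$$
The resonances of $X_q$ are the poles of the meromorphically continued resolvent $(\Delta-s(1-s))^{-1}$. They lie in $\{\Re(s)\le\delta\}$, and those near $\delta$ govern the error terms in the affine sieve \cite{BGS}. For large primes $q$, the cover $X_q\to X$ has group $SL_2(\F_q)$ \cite{Gamburd}, hence degree $\asymp q^3$.

Let $\M_q(\sigma,T)$ be the number of resonances of $X_q$, with multiplicity, such that $\Re(s)\ge\sigma$ and $|\Im(s)-T|\le1$. Jakobson and Naud \cite{JN} proved that for $\sigma>\delta/2$, $T\ge1$ and large primes $q$,
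\begin{equation}\label{JNbound}
\M_q(\sigma,T)\ll T^{\delta-\epsilon_1(\sigma)}q^{3-\epsilon_2(\sigma)},
\end{equation}
where $\epsilon_1,\epsilon_2>0$ are given in terms of the topological pressure. We recall what has been obtained since.
\begin{itemize}
\item Pohl and Soares \cite{PS} extended (\ref{JNbound}) to arbitrary covers. For a fixed surface, the exponent of $T$ was lowered to $2(\delta-\sigma)+\epsilon$ by Dyatlov \cite{Dyatlov}, and further by Cunningham \cite{Cunningham} and Soares \cite{Soares26}.
\item Resonance-free strips at high frequency are proved in \cite{Naud,DZahl,BD1,BD2,CD,Soares26}, and uniformly in covers in \cite{OW,MN}. The line conjectured in \cite{JN12} is $\Re(s)=\delta/2$.
\item When $\delta>1/2$, Lutsko \cite{Lutsko} bounds the number of $L^2$-eigenvalues with $s\ge\sigma>1/2$ by $q^{3-\delta(\sigma-1/2)/(2\delta-1)+\epsilon}$.
\item New resonances of $X_q$ stay at a uniform, inexplicit distance from $\Re(s)=\delta$ \cite{BGS,OW}. Explicit bounds are due to Gamburd \cite{Gamburd} for $\delta>5/6$, and to Calder\'on and Magee \cite{CM}, who reach $\delta/6+2/3$ for $\delta>4/5$. Soares \cite{SoaresHecke} treats Hecke covers at almost all prime levels, for large $\delta$ and under GRH.
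\end{itemize}

The natural target in the level aspect is the analogue of the density hypothesis of Sarnak and Xue \cite{SX}. For a cover of degree $d$ it predicts
\begin{equation}\label{SXbound}
O\big(d^{\,2(1-\sigma/\delta)+\epsilon}\big)
\end{equation}
resonances in $\Re(s)\ge\sigma$. The exponent interpolates linearly between $1$ at $\sigma=\delta/2$ and $0$ at $\sigma=\delta$.

We denote by $\M_q(\sigma)$ the number of resonances of $X_q$ in the {\it whole half-plane} $\Re(s)\ge\sigma$. The first statement holds at every level and removes $T$ from (\ref{JNbound}). The estimate behind it is also an ingredient of the main theorem.

\begin{thm}\label{all}
Let $\delta/2<\sigma\le\delta$. There is $T_0=T_0(\Gamma,\sigma)$ such that no finite cover of $X$ has a resonance with $\Re(s)\ge\sigma$ and $|\Im(s)|\ge T_0$. Moreover, for all $\epsilon>0$ and all integers $q\ge1$,
$$\M_q(\sigma)\ll_{\Gamma,\sigma,\epsilon}q^{3-2(2\sigma-\delta)+\epsilon}.$$
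\end{thm}

The exponent here comes from the injectivity radius of $X_q$, and it degenerates as $\delta\to0$. Our main result goes beyond that scale.

\begin{thm}\label{main}
There is a set $\mathcal P$ of primes, depending only on $\Gamma$ and omitting $O(x/\log^2x)$ of the primes up to $x$, such that for all $\delta/2<\sigma\le\delta$, $\epsilon>0$ and $q\in\mathcal P$,
$$\M_q(\sigma)\ll_{\Gamma,\sigma,\epsilon}q^{\mu(\sigma)+\epsilon},\qquad
\mu(\sigma)=\begin{cases}6\left(1-\dfrac\sigma\delta\right)&\text{if }\sigma\le\dfrac{2\delta}3,\\[3mm]
\dfrac{12(\delta-\sigma)}{4\delta-3\sigma}&\text{if }\sigma\ge\dfrac{2\delta}3.\end{cases}$$
\end{thm}

So (\ref{SXbound}) holds for $\delta/2<\sigma\le2\delta/3$ and almost all primes, however thin $\Gamma$ is. Let $\Gamma_1(q)$ be the group of $\gamma\in\Gamma$ that are unipotent upper triangular mod $q$. Its index is $\asymp q^2$.

\begin{cor}\label{coro}
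Let $q\in\mathcal P$.
\begin{enumerate}
\item For every $\delta/2<\sigma\le\delta$, the surface $\Gamma_1(q)\backslash\H$ has $O(q^{4(1-\sigma/\delta)+\epsilon})$ resonances in $\Re(s)\ge\sigma$. This is (\ref{SXbound}) in the full range.
\item If $\sigma>8\delta/9$ and $q\ge q_0(\Gamma,\sigma)$, then $X_q$ and $X$ have the same resonances in $\Re(s)\ge\sigma$, with the same multiplicities.
\end{enumerate}
\end{cor}

For these primes, (2) improves on \cite{CM} when $\delta<12/13$. We do not reach (\ref{SXbound}) for $X_q$ when $\sigma>2\delta/3$, and we cannot remove the exceptional primes.

The paper is organized as follows. In \S2 we set up transfer operators, using the partitions of Dyatlov and Zworski \cite{DZ}. In \S3 we prove that they have square-root cancellation at high frequency. In \S4 we deduce that a ball of $\Gamma$ is spread over a three-dimensional grid. This allows us to bound collisions mod $q$ by a larger sieve, in the tradition of Gallagher \cite{Gallagher}, Helfgott--Venkatesh \cite{HV} and Walsh \cite{Walsh}. The sieve does not give the second moment needed in the Hilbert--Schmidt method of \cite{JN}. In \S5 we therefore use a partition {\it depending on $q$}, in which each word is stopped at its first collision. The appendix contains an estimate of Dolgopyat type.

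Implied constants depend on $\Gamma$ and on the parameters fixed in each statement. The number $\epsilon>0$ is arbitrarily small and may change from line to line.

\section{Congruence transfer operators and Selberg's zeta functions}

\subsection{The Schottky picture}
By \cite{Button}, $\Gamma$ has a symmetric set $\mathcal A$ of free generators and discs $D_{\mathsf a}$, $\mathsf a\in\mathcal A$, orthogonal to $\R$ and with disjoint closures, such that $\mathsf a$ maps the exterior of $D_{\mathsf a^{-1}}$ onto $D_{\mathsf a}$. After a conjugation in $SL_2(\Z)$ the discs are bounded. Put $I_{\mathsf a}=\overline{D_{\mathsf a}}\cap\R$ and $\I=\bigcup I_{\mathsf a}$. We identify elements of $\Gamma$ with reduced words.

The {\it size} of $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\ne1$ is $|\gamma|=|\gamma^{-1}|=c^{-2}$, and we set $|1|=1$. Then
\begin{equation}\label{mob}
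\gamma'(z)=\frac{|\gamma|}{(z-\gamma^{-1}\infty)^2},\qquad \gamma z=\gamma\infty-\frac{|\gamma|}{z-\gamma^{-1}\infty}.
\end{equation}
If $\gamma=\gamma_0\mathsf a$ is reduced, its {\it cylinder} is $I_\gamma=\gamma_0I_{\mathsf a}$. It contains $\gamma\infty$. For $v\in\overline{D_{\mathsf b}}$, let $\mathscr W(v)$ be the set of words, including $1$, that do not end in $\mathsf b^{-1}$. We use the following standard facts, see \cite[\S2]{BD1} and \cite[\S3]{MN}.
\begin{itemize}
\item Sizes decay exponentially with word length, and $|\gamma_1\gamma_2|\asymp|\gamma_1||\gamma_2|$ for reduced products. We have $\|\gamma\|\asymp|\gamma|^{-1/2}$, and $|\gamma'(v)|\asymp|\gamma|$ for $\gamma\in\mathscr W(v)$.
\item The length of $I_\gamma$ is $\asymp|\gamma|$. The distance between two disjoint cylinders is comparable to the size of their longest common prefix.
\item There are $O(e^{\delta n})$ words of size $\asymp e^{-n}$. For suitable constants there are $\gg e^{\delta n}$, even with prescribed first and last letters.
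\end{itemize}

For real $n\ge0$, let $S_n$ be the set of words of size at most $e^{-n}$ that have no proper suffix of size at most $e^{-n}$. Put $Z_n(v)=S_n\cap\mathscr W(v)$. For $\alpha\in S_n$ and $0\le j\le n$, we write $\alpha_j$ for the suffix of $\alpha$ that lies in $S_j$. The {\it increment} $\alpha_{j+L}\alpha_j^{-1}$ has size $\asymp e^{-L}$. For $n>0$, the cylinders $I_{\gamma^{-1}}$, $\gamma\in S_n$, are the {\it cells of level $n$}. They are disjoint and cover $\Lambda$.

\subsection{Determinants and partitions}
Let $\rho$ be a finite-dimensional unitary representation of $\Gamma$. Let $Y$ be a family of finite sets $Y(z)\subset\mathscr W(z)$ that depend only on the disc containing $z$. We define
$$\lt_{Y,s}f(z)=\sum_{\gamma\in Y(z)}\gamma'(z)^s\rho(\gamma)^{-1}f(\gamma z)$$
on the vector-valued Bergman space of $\bigcup D_{\mathsf a}$. It is of trace class when $Y$ consists of non-empty words. When $Y$ consists of all admissible letters we write $\lt_s$. If $\rho$ is induced from the trivial representation of a subgroup $\Gamma'$ of finite index, then $\det(I-\lt_s)$ is the Selberg zeta function of $\Gamma'$ \cite{JN,PS}. Its zeros in $\Re(s)>0$ are the resonances of $\Gamma'\backslash\H$, with multiplicities \cite{PP,Borthwick}.

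A family $Z$ of non-empty words is a {\it partition} if every long enough word of $\mathscr W(z)$ has exactly one suffix in $Z(z)$. An example is $Z_n$, for $n>0$. If $Z^\circ$ denotes the family of proper suffixes of elements of $Z$, a telescoping sum gives (compare \cite{DZ,Soares26})
\begin{equation}\label{factor}
I-\lt_{Z,s}=\lt_{Z^\circ,s}(I-\lt_s).
\end{equation}
Since $\lt_{Z^\circ,s}-I$ is of trace class, $\det(I-\lt_{Z,s})$ is an entire multiple of $\det(I-\lt_s)$.

For $s$ in a fixed compact set, the term attached to a single word $\gamma\ne1$ has, in the scalar case, Hilbert--Schmidt norm $O(|\gamma|^{\Re(s)})$. Let $\rho$ be the regular representation of $\Gamma/\Gamma(q)$. Suppose that $Y$ consists of $N$ words of size $\asymp e^{-n}$, at most $m$ in each residue class mod $q$. Distinct classes are orthogonal for the Hilbert--Schmidt product, so
\begin{equation}\label{norms}
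\|\lt_{Y,s}\|\ll e^{-n\Re(s)}N,\qquad \|\lt_{Y,s}\|_{HS}^2\ll q^3e^{-2n\Re(s)}mN .
\end{equation}

\section{Square-root cancellation at high frequency}

\subsection{The model matrices}
For $v\in\I$ and $\gamma\in\mathscr W(v)$, put
$$x_\gamma(v)=\tfrac12(\log\gamma')'(v)=\frac1{\gamma^{-1}\infty-v}.$$
These numbers are bounded, and the chain rule gives
\begin{equation}\label{cocycle}
x_{\pi\alpha}(v)=x_\alpha(v)+\alpha'(v)\,x_\pi(\alpha v).
\end{equation}
The points $x_\alpha(v)$, $\alpha\in Z_n(v)$, are $\gg e^{-n}$ apart, and $x_\alpha(v)-x_{\alpha_j}(v)=O(e^{-j})$. For $v,w\in\I$ and $\lambda\asymp e^n$, define
$$K=K(n,\lambda,v,w)=\Big(e^{\ii\lambda x_\alpha(v)x_\beta(w)}\Big)_{\beta\in Z_n(w),\ \alpha\in Z_n(v)}.$$

\begin{propo}\label{fup}
Uniformly in $\lambda,v,w$, we have $\|K\|\ll_\epsilon e^{(\delta/2+\epsilon)n}$.
\end{propo}

This is a fractal uncertainty principle in the sense of \cite{DZahl}. The proof has three steps. First, any exponent above $\delta/2$ can be improved for most $\lambda$. Second, a given $K$ is a product of smaller matrices of the same kind, with varying frequencies. Third, few entries of $K$ can avoid the good frequencies throughout this product.

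We write $\|M\|_k$ for the Schatten norm, $|M|=(M^*M)^{1/2}$, and
$$\|M\|_{(k)}=\max_U\ (\#U)^{-1/k}\|M\one_U\|_k\qquad(k\ge2),$$
where $U$ runs over the non-empty sets of columns. A matrix $F(y,x)=\sum g_l(y)f_l(x)$ with $\sum\|f_l\|_\infty\|g_l\|_\infty\le C$ is called a {\it multiplier} of norm at most $C$. Multipliers form a Banach algebra under the entrywise product. Multiplying entrywise by $F$ increases each of our norms by a factor at most $C$. By Fourier series, a function with bounded derivatives of finitely many bounded row and column variables is a multiplier of norm $O(1)$.

\begin{lem}\label{sample}
Let $M=(e^{\ii\lambda'x_ay_b})$, with $\lambda'=\lambda+O(1)$, $x_a=x_{\hat a}(v)+O(e^{-n})$ and $y_b=x_{\hat b}(w)+O(e^{-n})$. Suppose that $a\mapsto\hat a\in Z_n(v)$ is at most $R$ to one and $b\mapsto\hat b\in Z_n(w)$ is at most $R'$ to one. Then $\|M\|\ll\sqrt{RR'}\,\|K\|$. If $R,R'\ll1$, then also $\|M\|_{(k)}\ll\|K\one_U\|_{(k)}$, where $U$ is the set of the $\hat a$.
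\end{lem}
\noindent{\it Proof.} The quotient of corresponding entries is a smooth function of $x_{\hat a}$, $y_b$, $x_a$ and the errors multiplied by $e^n$. It is therefore a bounded multiplier. What remains is a submatrix of $K$ with repeated rows and columns. $\square$

\medskip
Let $\chi=\limsup n^{-1}\log\sup_{\lambda,v,w}\|K\|$, and define $\chi_k$ in the same way from $\|K\|_{(k)}$. By Lemma \ref{sample}, these numbers do not depend on the constants in $\lambda\asymp e^n$. Since $K$ has $O(e^{\delta n})$ columns,
\begin{equation}\label{dk}
0\le k(\chi-\chi_k)\le\delta .
\end{equation}
Until the end of \S\ref{endfup} we assume, for a contradiction, that
$$\kappa:=\chi-\delta/2>0 .$$

By (\ref{cocycle}), the submatrix of $K$ formed by the words with given suffixes $\alpha$ and $\beta$ is, up to unimodular row and column factors, a matrix with frequency $\lambda\alpha'(v)\beta'(w)$ and base points $\alpha v$, $\beta w$. We call this {\it rescaling}, and always combine it with Lemma \ref{sample}.

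\subsection{Two observations on matrices}
The first is the butterfly factorization of numerical analysis, see \cite{CDY}. Let $\Phi$ be smooth on a product of two compact intervals, and let the columns $x$ and the rows $y$ be points of these intervals. Suppose that both sets carry nested partitions into cells of levels $j\ge0$. The cell of level $j$ containing $x$ has a marked point $x_j=x+O(e^{-j})$, and likewise for $y$. For $K$, a cell is the set of words with a given suffix $\alpha_j$, and its marked point is $x_{\alpha_j}(v)$.

\begin{lem}\label{butterfly}
Let $i_0>\dots>i_m$ and $j_0<\dots<j_m$ satisfy $\lambda e^{-i_l-j_l}\le\varkappa$ for all $l$. Suppose that all $x$ lie in one cell of level $i_m$, and all $y$ in one cell of level $j_0$. Then
$$e^{\ii\lambda\Phi(x,y)}=F(y,x)\prod_{l<m}e^{\ii\lambda\left(\Phi(x_{i_l},y_{j_{l+1}})-\Phi(x_{i_l},y_{j_l})\right)},$$
where $F$ is a multiplier of norm at most $e^{C\varkappa(m+1)}$.
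\end{lem}
\noindent{\it Proof.} Write $\Phi(x,y)-\Phi(x,y_{j_0})$ as the sum of the differences $\Phi(x,y_{j_{l+1}})-\Phi(x,y_{j_l})$, $0\le l\le m$, where $y_{j_{m+1}}$ stands for $y$. Replacing $x$ by $x_{i_l}$ in the $l$-th difference changes it by $(x-x_{i_l})(y_{j_{l+1}}-y_{j_l})$ times an average of $\partial_x\partial_y\Phi$. After multiplication by $\lambda$, this error is a multiplier of norm $O(\varkappa)$, and we exponentiate. The term $\Phi(x,y_{j_0})$ depends only on $x$, and the modified last difference depends only on $y$. $\square$

\medskip
Call the pair of cells of $x$ and $y$, at levels $i_l$ and $j_l$, the {\it state} at step $l$. The product in the lemma is an entry of a matrix product $B_{m-1}\cdots B_0$, where $B_l$ maps states at step $l$ to states at step $l+1$. The matrix $B_l$ is a direct sum of {\it blocks}, indexed by the pairs of cells of levels $i_{l+1}$ and $j_l$. Up to unimodular column factors, a block has entries $e^{\ii\lambda\Phi(x_{i_l},y_{j_{l+1}})}$. Each pair $(x,y)$ determines one sequence of states. So discarding the entries whose state at step $l$ lies in a given set amounts to deleting columns of $B_l$.

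The second observation uses the Araki--Lieb--Thirring inequality \cite{Araki}: for $k\ge2$, $Q=|B|^k$ and $P=|A^*|^k$,
\begin{equation}\label{ALT}
\|BA\|_k^k\le\Tr(QP),\qquad\|BA\|_{2k}^{2k}\le\Tr(QPQP).
\end{equation}
Part (1) below is an exhaustion argument in the spirit of Maurey's factorization theorem.

\begin{lem}\label{columns}
Let $k\ge2$.
\begin{enumerate}
\item Let $M$ be a random matrix with column set $V$, such that $\E\|M\one_U\|_k^k\le N\#U$ for every $U\subset V$. There are non-random sets $V=V_0\supset\dots\supset V_\ell=\emptyset$, with $\ell\ll\log(2\#V)$, such that $\E\,|M\one_{V_l}|^k(x,x)\le2N$ for $x\in V_l\setminus V_{l+1}$.
\item Let the states be pairs $(I,J)$, and let $AA^*$ be block diagonal in $I$. Let $B$ be a direct sum of blocks $B_\omega$, each with at most $\nu$ columns, all having the same $J$. Then
$$\|BA\|_k\ll\log(2\nu)\,\max_\omega\|B_\omega\|_{(k)}\,\|A\|_k .$$
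\end{enumerate}
\end{lem}
\noindent{\it Proof.} (1) Let $V_{l+1}$ be the set of $x\in V_l$ at which the inequality fails. The expected trace is at most $N\#V_l$, so $\#V_{l+1}\le\#V_l/2$.

(2) Apply (1) to each block, with $N=\max\|B_\omega\|_{(k)}^k$. This gives
\begin{equation}\label{split}
B=\sum_lB^{(l)}\one_{U_l},
\end{equation}
with $O(\log2\nu)$ terms. Here $B^{(l)}$ is $B$ with some columns deleted, and $Q=|B^{(l)}|^k$ has diagonal entries at most $2N$ on $U_l$. The matrix $Q$ is block diagonal in $J$. The matrix $P=|(\one_{U_l}A)^*|^k$ is block diagonal in $I$ and supported on $U_l$. So only diagonal entries contribute to $\Tr(QP)$, and
\begin{equation}\label{QP}
\Tr(QP)\le2N\,\Tr P\le2N\|A\|_k^k .
\end{equation}
We conclude by (\ref{ALT}). $\square$

\subsection{Averaging over the frequency}
Fix $k\ge2$ and define $\chi^*$ by
$$2k\chi^*=k\chi+k\chi_k-\kappa/4 .$$

\begin{lem}\label{good}
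Let $n$ be large and $v,w\in\I$. For the integers $\lambda\asymp e^n$, one can divide the columns of $K(n,\lambda,v,w)$ into good and bad ones in such a way that each $\alpha\in Z_n(v)$ is bad for at most $e^{(1-\kappa/5)n}$ values of $\lambda$, and
$$\|K\one_{\rm good}\|_{(2k)}\ll ne^{\chi^*n}.$$
\end{lem}
\noindent{\it Proof.} We first show that for each fixed set $U$ of columns,
\begin{equation}\label{mean}
\E_\lambda\|K\one_U\|_{2k}^{2k}\ll e^{(k\chi+k\chi_k-\kappa/2+\epsilon)n}\,\#U .
\end{equation}
Changing $\lambda$ by $O(1)$ introduces a bounded multiplier. It is therefore enough to average over real $\lambda=\lambda_0+u$, with $\lambda_0$ fixed and $|u|\le e^{n/2}$.

Apply Lemma \ref{butterfly} at frequency $\lambda_0$, with levels $(n,n/2,0)$ for $x$ and $(0,n/2,n)$ for $y$. This gives two factors $A=\bigoplus A_I$ and $B=\bigoplus B_J$. The intermediate states are the pairs $(I,J)$ of cells of level $n/2$, with marked points $x_I,y_J$. Since $e^{\ii u(xy-x_Iy_J)}$ is a bounded multiplier,
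$$\|K\one_U\|_{2k}\ll\|BD_uA\one_U\|_{2k},\qquad D_u=\mathrm{diag}(e^{\ii ux_Iy_J}).$$
By rescaling, the blocks of $A$ and $B$ have norm $\ll e^{(\chi/2+\epsilon)n}$ and $(k)$-norm $\ll e^{(\chi_k/2+\epsilon)n}$.

Let $S$ be a set of cells whose marked points lie in an interval of length $2e^{-n/4}$. It is covered by $O(1)$ cells of level $n/4$. On each of these, $\one_SA_I$ rescales to frequency $\asymp e^{n/4}$, with each column repeated $O(e^{\delta n/4})$ times. The same applies to $B_J\one_S$, with rows in place of columns. Hence
\begin{equation}\label{local}
\|\one_SA_I\|+\|B_J\one_S\|\ll e^{(\chi/4+\delta/8+\epsilon)n}=e^{(\chi/2-\kappa/4+\epsilon)n}.
\end{equation}

Split $B$ as in (\ref{split}) and fix one of the $O(n)$ terms. Put $Q=|B^{(l)}|^k=\bigoplus Q_J$ and $P=|(\one_{U_l}A\one_U)^*|^k=\bigoplus P_I$. Neither depends on $u$. By (\ref{ALT}), we must bound the mean of the non-negative quantity $\Tr(QD_uPD_u^*)^2$, which equals
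$$\sum_{I,I',J,J'}Q_J(I,I')P_{I'}(J,J')Q_{J'}(I',I)P_I(J',J)\,e^{-\ii u(x_I-x_{I'})(y_J-y_{J'})}.$$
Majorize the average by a weight $\varphi(ue^{-n/2})\ge0$ with $\hat\varphi$ supported in $[-1,1]$. Only terms with $|x_I-x_{I'}|\le e^{-n/4}$ or $|y_J-y_{J'}|\le e^{-n/4}$ survive. By $2ab\le a^2+b^2$ and symmetry, the mean is
$$\ll\sum|P_I(J,J')|^2|Q_J(I,I')|^2,$$
where the sum is over these terms.

For a positive matrix $P$, we have $\sum_{J'\in S}|P(J,J')|^2\le\|\one_SP\one_S\|\,P(J,J)$. Moreover
$$\|\one_SP_I\one_S\|\le\|\one_SA_I\|^2\|A\|^{k-2},\qquad\|\one_SQ_J\one_S\|\le\|B_J\one_S\|^2\|B\|^{k-2}.$$
Use (\ref{local}) for the variable that is localized, and the full norm for the other one. The mean is then
$$\ll e^{(k\chi-\kappa/2+\epsilon)n}\sum_{I,J}P_I(J,J)Q_J(I,I).$$
By (\ref{QP}), the last sum is $\ll e^{(k\chi_k/2+\epsilon)n}\|A\one_U\|_k^k\ll e^{(k\chi_k+\epsilon)n}\#U$. This proves (\ref{mean}).

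Now apply Lemma \ref{columns}(1), with exponent $2k$, to $K$ at a random integer frequency. Call $\alpha\in V_l\setminus V_{l+1}$ bad if $|K\one_{V_l}|^{2k}(\alpha,\alpha)>e^{2k\chi^*n}$. Markov's inequality bounds the number of $\lambda$ for which this happens. If $U$ is a set of good columns in $V_l\setminus V_{l+1}$, then (\ref{ALT}) gives
$$\|K\one_U\|_{2k}^{2k}\le\Tr\big(|K\one_{V_l}|^{2k}\one_U\big)\le e^{2k\chi^*n}\#U .$$
There are $O(n)$ values of $l$, and the proof is complete. $\square$

\subsection{Few words meet only bad frequencies}
A {\it window} of length $L$ is an interval $[j,j+L]\subset[0,n]$ with $j\in L\Z$. For each $L$ fix an $e^{-L}$-net of $\I$ with $O(e^L)$ points. Let $\hat z$ denote a nearest point of the net in the same interval $I_{\mathsf a}$ as $z$. Given $c>0$, a {\it test} on this window is a condition on $\alpha\in Z_n(v)$ of the form
$$\log\alpha_j'(v)\in E\big(\widehat{\alpha_jv},\ \alpha_{j+L}\alpha_j^{-1}\big),$$
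where each of the sets $E(\cdot,\cdot)$ is covered by $e^{(1-c)L}$ intervals of length $e^{-L}$.

\begin{lem}\label{tests}
Let $\delta/2<g<\delta$ and $0<c<1$. There is $\eta>0$ for which one can find increasing integers $L_1\,|\,L_2\,|\cdots|\,L_H\,|\,L_*$, with $L_1$ arbitrarily large, having the following property. Let $L_*\,|\,n$. For each $h\le H$, let a test be given on all but a proportion $\eta$ of the windows of length $L_h$. Then at most $e^{gn}$ words of $Z_n(v)$ pass all the tests.
\end{lem}
\noindent{\it Proof.} This is a counting form of the entropy decrement argument \cite{Tao}. Fix $\delta/2<g_1<g$, and let $R$ be given by Lemma \ref{equi} for $g_1$ and $c$. We choose integers
$$P_0,\ L_1,\ P_1,\ \dots,\ L_H,\ P_H=L_*,$$
with $P_0$ large, and each one a sufficiently large multiple of the one before. For a window $T=[i,i+P]$, let $\mathcal D(T)$ be the set of increments $\alpha_{i+P}\alpha_i^{-1}$ of the words that pass all the tests. Define the excess
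$$e(T)=\max\big(0,\ P^{-1}\log\#\mathcal D(T)-g_1\big)\in[0,\delta].$$

Put $(P,L,P')=(P_{h-1},L_h,P_h)$. Let $T=[i,i+P']$ be a window, and let $T_1,\dots,T_m$ be its subwindows of length $P$. Let $\bar e$ be the mean of the $e(T_l)$. Clearly $e(T)\le\bar e$. We claim that if at least half of the windows of length $L$ in $T$ carry a test, then
\begin{equation}\label{decrement}
e(T)\le\max(0,\bar e-c_1)\le(1-c_1/\delta)\,\bar e,
\end{equation}
where $c_1\in(0,\delta)$ depends only on $c$ and $g_1$.

To count $\mathcal D(T)$, fix the first and last letters of the increments $\pi_1,\dots,\pi_m$ over the $T_l$. This can be done in $C^m$ ways. Fix also a pair $(z,\vartheta)$ within $O(e^{-L})$ of $(\alpha_iv,\log\alpha_i'(v))$, in one of $O(e^{2L})$ ways. The possible $\pi_l$ then lie in a set of words of size $\asymp e^{-P}$ with the prescribed letters. We enlarge this set if necessary so that its cardinality lies between $e^{g_1P}$ and $2e^{(g_1+e(T_l))P}$. Choose the $\pi_l$ independently and uniformly in these sets.

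The test on a window starting at $j=i+lP$ forces $\log(\pi_l\cdots\pi_1)'(z)$ into a union of $O(e^{(1-c)L})$ intervals of length $e^{-L}$. This union can be chosen to depend only on the next $L/P$ increments and the last $3L/P$ ones, because the latter leave $O(1)$ possibilities for $\widehat{\alpha_jv}$. By Lemma \ref{equi}, this event has probability at most $e^{-cL/3}$, conditionally on $\pi_1,\dots,\pi_{l-RL/P}$.

We can select $P'/(4(R+1)L)$ tested windows whose starting points are at least $(R+1)L$ apart from each other and from $i$. So the probability of passing all the tests is at most $\exp(-cP'/(12(R+1)))$. The factors $C^m$, $2^m$ and $e^{2L}$ use up less than half of this gain when $P_0$ and $P'/L$ are large. This proves (\ref{decrement}).

Let $e_h$ be the mean excess of the windows of length $P_h$. The claim applies to all but a proportion $2\eta$ of them, so
$$e_h\le(1-c_1/\delta)\,e_{h-1}+2\eta\delta .$$
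Choose $H$ large and $\eta$ small, in terms of $c_1$ and $g-g_1$ only, so that $e_H\le g-g_1$. The number of words that pass is at most $e^{(g_1+e_H)n}\le e^{gn}$. $\square$

\subsection{Proof of Proposition \ref{fup}}\label{endfup}
Let $2k\kappa>\delta$, so that $\chi_{2k}>\delta/2$ by (\ref{dk}). We claim that $\chi_{2k}\le\chi^*$. This means that
$$2k(\chi-\chi_{2k})\ge k(\chi-\chi_k)+\kappa/4,$$
and doubling $k$ repeatedly then contradicts (\ref{dk}).

Suppose that $\chi_{2k}>\chi^*$. Apply Lemma \ref{tests} with $\delta/2<g<\min(\delta,\chi_{2k})$ and $c=\kappa/6$. By rescaling, it is enough to bound $\|K\|_{(2k)}$ when $L_*\,|\,n$.

Let $(\alpha,\beta)$ be an entry of $K$, and let $[j,j+L]$ be a window of one of the lengths $L_h$. Consider the step that leads from the state $(\alpha_{n-j},\beta_j)$ to the state $(\alpha_{n-j-L},\beta_{j+L})$. Its block rescales to
$$\lambda'=\lambda\,\alpha_{n-j-L}'(v)\,\beta_j'(w)\asymp e^L,\qquad v'=\alpha_{n-j-L}v,\qquad w'=\beta_jw,$$
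and the column used is $\pi=\alpha_{n-j}\alpha_{n-j-L}^{-1}$. Attach to $\pi$ a fixed word $\hat\pi\in Z_L(v')$ which is a suffix of $\pi$ or has $\pi$ as a suffix. Call the window {\it good} for $(\alpha,\beta)$ if $\hat\pi$ is a good column of $K(L,\lfloor\lambda'\rfloor,\hat v',\hat w')$. This depends only on the state at time $j$.

Let $\Pi(\alpha,\beta)$ be the set of maximal good windows. It takes at most $4^{n/L_1}$ values. We write $K=\sum_\Pi K_\Pi$, where $K_\Pi$ keeps the entries with $\Pi(\alpha,\beta)=\Pi$.

{\it Case 1: the windows of $\Pi$ have total length at least $\eta n$.} Complete $\Pi$ by windows of length $L_1$ to a subdivision of $[0,n]$, and apply Lemma \ref{butterfly} along it. The condition $\Pi(\alpha,\beta)=\Pi$ says that the members of $\Pi$ are good, and that all windows not contained in a member are bad. All these windows start at points of the subdivision. So the condition only deletes columns of the factors $B_l$.

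By Lemmas \ref{sample} and \ref{good}, a block belonging to a member of $\Pi$ of length $L$ then has $(2k)$-norm $\ll Le^{\chi^*L}$. The other blocks have $(2k)$-norm $\ll e^{(\chi_{2k}+\epsilon)L_1}$. The product $B_{l-1}\cdots B_0\one_U$ is block diagonal in the current cell of $x$, so Lemma \ref{columns}(2) applies at each step. If $L_1$ is large in terms of $\epsilon$, we obtain
$$\|K_\Pi\|_{(2k)}\le\exp\big((\chi_{2k}-\eta(\chi_{2k}-\chi^*)+2\epsilon)\,n\big).$$

{\it Case 2: the total length is less than $\eta n$.} At each length $L_h$, all but a proportion $\eta$ of the windows are bad, and this set of windows is determined by $\Pi$. For fixed $\alpha$, Lemma \ref{good} shows that being bad on $[j,j+L]$ is a test on $\beta$. For fixed $\beta$, it is a test on $\alpha$ on the window $[n-j-L,n-j]$. By Lemma \ref{tests}, each row and each column of $K_\Pi$ has at most $e^{gn}$ non-zero entries. Schur's test gives $\|K_\Pi\|_{(2k)}\le\|K_\Pi\|\le e^{gn}$.

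Since $\eta$ does not depend on $L_1$, we may take $\epsilon$ small and then $L_1$ large. Summing over $\Pi$ gives $\|K\|_{(2k)}\ll e^{(\chi_{2k}-c')n}$ with $c'>0$, which contradicts the definition of $\chi_{2k}$. $\square$

\subsection{Back to transfer operators}
For a vector-valued $C^1$ function $f$ on $\I$ and large $|t|$, put
$$\|f\|_{[t]}^2=\sum_I\sup_I\big(\|f\|^2+t^{-2}\|f'\|^2\big),$$
where $I$ runs over the cells of level $\log|t|$.

\begin{propo}\label{transfer}
Let $s=\sigma+\ii t$ with $0\le\sigma\le1$. If $n\ge n_0(\Gamma)$ and $|t|\ge e^{2n}$, then, uniformly in $\rho$,
$$\|\lt_{Z_n,s}f\|_{[t]}\ll_\epsilon e^{(\delta/2-\sigma+\epsilon)n}\|f\|_{[t]} .$$
\end{propo}
\noindent{\it Proof.} Let $I_\omega$ run over the cells of level $\log|t|-n+C_1$, and put $v=\omega\infty$, $w=\omega^{-1}\infty$. If the constant $C_1$ is large, each cylinder $I_{\gamma\omega}$, $\gamma\in Z_n(v)$, lies in a single cell of level $\log|t|$. Each such cell contains $O(1)$ of these cylinders.

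Fix $\omega$. The cells of level $\log|t|$ inside $I_\omega$ are cylinders $I_{\omega\beta}$ with $|\beta|\asymp e^{-n}$. Choose any point $z_\beta$ in each of them. By (\ref{mob}), we have $z_\beta=v-|\omega|y_\beta$ with $y_\beta=x_{\beta^{-1}}(w)+O(e^{-n})$, and
$$\gamma'(z_\beta)^s=\gamma'(v)^s\big(1+|\omega|x_\gamma(v)y_\beta\big)^{-2s}.$$
Since $|t||\omega|^2\ll1$, the last factor is $e^{-2\ii t|\omega|x_\gamma(v)y_\beta}$ times a bounded multiplier. Moreover $|t||\omega|\asymp e^n$. By Proposition \ref{fup} and Lemma \ref{sample}, the matrix $(\gamma'(z_\beta)^s)$ has norm $\ll e^{(\delta/2-\sigma+\epsilon)n}$, and so does its tensor product with any identity.

With $z_0$ the left endpoint of $I_\omega$, write
$$f(\gamma z_\beta)=f(\gamma z_0)+\int_{I_\omega}\one_{u<z_\beta}\,\gamma'(u)f'(\gamma u)\,du .$$
The integral of $\gamma'$ over $I_\omega$ is $O(1/|t|)$. Minkowski's inequality therefore gives
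$$\sum_\beta\|\lt_{Z_n,s}f(z_\beta)\|^2\ll e^{2(\delta/2-\sigma+\epsilon)n}\sum_\gamma\sup_{I_{\gamma\omega}}\big(\|f\|^2+t^{-2}\|f'\|^2\big).$$

The function $t^{-1}(\lt_{Z_n,s}f)'$ has two parts. The first carries the extra factor $2st^{-1}x_\gamma(z_\beta)$, which is a bounded multiplier. The second involves $\gamma'(z_\beta)^{s+1}t^{-1}f'(\gamma z_\beta)$, for which the trivial bound $e^{(\delta-\sigma-1)n}$ is enough. We conclude by summing over $\omega$. $\square$

\medskip
Fix $\sigma>\delta/2$, and then fix $n$ so large that $\lt_{Z_n,s}$ contracts $\|\cdot\|_{[t]}$ by a factor $1/2$ whenever $\sigma\le\Re(s)\le1$ and $|t|\ge e^{2n}$. By (\ref{factor}), a fixed vector of $\lt_s$ is fixed by $\lt_{Z_n,s}$. It therefore vanishes on all the cells, and hence everywhere by holomorphy. This proves the first assertion of Theorem \ref{all}.

\section{A larger sieve for collisions mod $q$}

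\subsection{A grid in the group}
Let $n$ be a large integer, and put
$$r=e^{\delta n/3},\qquad R_1=\lceil e^{n/3}\rceil,\qquad R_2=\lceil e^{n/2}/r\rceil .$$
To $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in S_n$ we attach
$$\tau(\gamma)=\Big(\frac{R_1a}c,\ \frac{R_1d}c,\ \frac c{R_2}\Big),\qquad k(\gamma)=\lfloor\tau(\gamma)\rfloor\in\Z^3 .$$
The points $a/c=\gamma\infty$ and $-d/c=\gamma^{-1}\infty$ are within $O(e^{-n})$ of $\Lambda$, and $|c|\asymp e^{n/2}$. So each coordinate $k_i$ takes its values in a set $\mathcal K_i$ of $O(r)$ integers. Call two words {\it neighbours} if their vectors $k$ are at sup-distance at most $A$, where $A$ is a large absolute constant.

There are $O(r^3)$ words and $O(r^3)$ boxes. The next lemma says that the words are spread almost evenly among the boxes.

\begin{lem}\label{grid}
The number of pairs of neighbours in $S_n$ is $O(r^3e^{\epsilon n})$.
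\end{lem}
\noindent{\it Proof.} Fix a large integer $m$ and put $n'=n/(3m)$. Removing suffixes one after another, we write each $\gamma\in S_n$ as a reduced product
$$\gamma=\alpha\,\pi_m\cdots\pi_1\,\beta,\qquad\beta\in S_{n/3},\quad\pi_l\in S_{n'},\quad|\alpha|\asymp_me^{-n/3}.$$
The vector $k(\gamma)$ leaves $O(1)$ possibilities for $(\alpha,\beta)$. By Cauchy--Schwarz, it is enough to count the pairs with the same $k$, $\alpha$ and $\beta$. For such a pair, the two values of
$$\log|\gamma|=\log|\beta|+\log(\alpha\pi_m\cdots\pi_1)'(\beta\infty)$$
differ by $O(1/r)$.

Let $f_{\alpha,t}$ be equal to $(\alpha')^{\ii t}$ at the points $z\in\I$ with $\alpha\in\mathscr W(z)$, and to $0$ elsewhere. Put $F_{\alpha,t}=\lt_{Z_{n'},\ii t}^mf_{\alpha,t}$, with $\rho$ trivial. Positivity of the Fej\'er kernel bounds the number of pairs by a constant times
$$\sum_{\alpha,\beta}\frac1r\int_{-r}^r|F_{\alpha,t}(\beta\infty)|^2\,dt .$$
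There are $O(r)$ choices for each of $\alpha$ and $\beta$, and $|F_{\alpha,t}|\ll r$. So the range $|t|\le e^{2n'}$ contributes $O(r^3e^{2n'})$.

For $e^{2n'}\le|t|\le r$, each cell of level $\log|t|$ contains $O(r|t|^{-\delta})$ of the points $\beta\infty$, and $\|f_{\alpha,t}\|_{[t]}^2\ll|t|^\delta$. Applying Proposition \ref{transfer} $m$ times, we get
$$\sum_\beta|F_{\alpha,t}(\beta\infty)|^2\ll r|t|^{-\delta}\cdot re^{\epsilon n}|t|^\delta=r^2e^{\epsilon n}.$$
The total is $O(r^3(e^{2n'}+e^{\epsilon n}))$, and $m$ is arbitrary. $\square$

\subsection{The determinant}
We now use a variant of the determinant method of Bombieri and Pila \cite{BP}. The grid is what makes the determinant non-zero. In the rest of this section $q$ denotes a prime.

\begin{lem}\label{det}
If $S\subset S_n$ contains no two distinct neighbours, then
$$\sum_q\big(\#S-\#(S\bmod q)\big)\log q\ll nr\,\#S .$$
\end{lem}
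\noindent{\it Proof.} Consider the matrix indexed by $S$ with entries
$$M(\gamma_1,\gamma_2)=\prod_{i=1}^3\frac1{1+(\tau_i(\gamma_2)-k_i(\gamma_1))^2}.$$
Its diagonal entries lie in $[1/8,1]$. The vectors $k(\gamma)$, $\gamma\in S$, are at mutual distance greater than $A$. So the off-diagonal entries of each column add up to $O(1/A)$, which is less than $1/8$ for $A$ large. Hence $0<|\det M|\le2^{\#S}$.

Write $\tau_i=p_i/p_i'$, with $(p_i,p_i')$ equal to $(R_1a,c)$, $(R_1d,c)$ and $(c,R_2)$ respectively. Multiply each column by the value at its index of
$$\prod_{i=1}^3\ \prod_{k\in\mathcal K_i}\big(p_i'^2+(p_i-kp_i')^2\big),$$
which is a positive integer of size $e^{O(nr)}$. Each row now consists of the values of one polynomial in $a,c,d$ with integer coefficients. So words that are congruent mod $q$ give congruent columns, and the new determinant is divisible by $q^{\#S-\#(S\bmod q)}$. It is a non-zero integer of size $e^{O(nr\#S)}$. $\square$

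\medskip
Divide $S_n$ into $O(n)$ {\it classes}. Class $m$, where $m$ is a power of $2$, consists of the words whose number of neighbours, themselves included, lies in $[m,2m)$. The classes do not depend on $q$. Let $C_n(q)$ be the set of words of $S_n$ that are congruent mod $q$ to another word of the same class. For bounded $n$ we use a single class.

\begin{propo}\label{sieve}
We have $\sum_q\#C_n(q)\log q\ll e^{(4\delta/3+\epsilon)n}$.
\end{propo}
\noindent{\it Proof.} Fix a class $m$, with $N_m$ elements. For each $q$, choose disjoint congruent pairs in this class that cover at least two thirds of its intersection with $C_n(q)$. For a given pair of distinct words, the sum of $\log q$ over the primes at which they are congruent is $O(n)$. By Lemma \ref{grid}, the pairs of neighbours therefore contribute $O(r^3e^{\epsilon n})$ in total.

For the other pairs, mark each word of the class independently with probability $p=1/(8m)$. Let $S$ be the set of marked words that have no other marked neighbour. A pair of non-neighbours lies in $S$ with probability at least $p^2(1-4mp)=p^2/2$. The number of chosen pairs inside $S$ is at most $\#S-\#(S\bmod q)$. Taking expectations in Lemma \ref{det}, we find that these pairs contribute
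$$\ll p^{-2}\cdot nr\cdot pN_m\ll nr\,mN_m .$$
Finally $\sum_mmN_m\ll r^3e^{\epsilon n}$ by Lemma \ref{grid}, and $r^4=e^{4\delta n/3}$. $\square$

\medskip
We can now define $\mathcal P$. For $Q$ a power of $2$ and $Q\le q<2Q$, put
$$n_q=\Big\lceil\frac{3\log Q}\delta\Big\rceil,\qquad W_q=\max_{1\le n\le n_q}e^{-4\delta n/3}\,\#C_n(q).$$
By Proposition \ref{sieve}, the sum $\Theta(Q)$ of these $W_q$ is $O_\epsilon(Q^\epsilon)$ for every $\epsilon$. Let $\mathcal P$ consist of the primes with $W_q\le\Theta(Q)(\log Q)^2/Q$. At most $Q/(\log Q)^2$ primes of $[Q,2Q)$ are omitted, and
\begin{equation}\label{collisions}
\#C_n(q)\ll_\epsilon e^{4\delta n/3}q^{\epsilon-1}\qquad(q\in\mathcal P,\ 1\le n\le n_q).
\end{equation}

\section{The density bounds, proof of the two theorems}

In this section $\rho$ is the regular representation of $\Gamma/\Gamma(q)$. We fix $\delta/2<\sigma_0<\sigma\le\delta$, with $\sigma_0$ as close to $\sigma$ as we wish. We may assume that $q$ is large.

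\subsection{Applying Jensen's formula}
The resonances counted by $\M_q(\sigma)$ lie in the rectangle $[\sigma,\delta]+\ii[-T_0,T_0]$, which does not depend on $q$. Fix a closed disc $\mathbb D\subset\{\Re(s)\ge\sigma_0\}$, with real centre $s_0\ge2$, that contains this rectangle in its interior.

\begin{lem}\label{jensen}
Let $Z$ be a partition, and let $\lt_{Z,s}=E_s+M_s$ be a sum of two holomorphic families of trace class operators. Suppose that $\|E_s\|\le1/2$ and $\|M_s\|_{HS}^2\le H$ on $\mathbb D$, and that $\|M_{s_0}\|\le1/4$. Then $\M_q(\sigma)\ll H$.
\end{lem}
\noindent{\it Proof.} Put $N_s=(I-E_s)^{-1}M_s$, so that $I-\lt_{Z,s}=(I-E_s)(I-N_s)$. By (\ref{factor}), the regularized determinant $\zeta(s)={\det}_2(I-N_s)$ vanishes at each resonance in $\mathbb D$, at least to its multiplicity. On $\mathbb D$ we have $\log|\zeta|\le\frac12\|N_s\|_{HS}^2\le2H$, see \cite[Chapter 9]{Simon}. Since $\|N_{s_0}\|\le1/2$,
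$$\log|\zeta(s_0)|\ge-\sum_{l\ge2}\frac1l\,|\Tr N_{s_0}^l|\ge-\|N_{s_0}\|_{HS}^2\ge-4H .$$
Jensen's formula gives the result. $\square$

\subsection{End of the proof of Theorem \ref{all}}
We use the familiar fact that $\Tr\gamma\equiv2\bmod q^2$ for $\gamma\in\Gamma(q)$. Choose $n$ so that $e^n$ is a small constant times $q^2$. If $\gamma_1,\gamma_2\in S_n$ are congruent mod $q$, then $|\Tr(\gamma_1^{-1}\gamma_2)|<q^2-2$, so this trace equals $2$. As $\Gamma$ has no parabolic element, $\gamma_1=\gamma_2$. By (\ref{norms}), Lemma \ref{jensen} applies to $Z=Z_n$ with $E_s=0$ and
$$H\ll q^3e^{(\delta-2\sigma_0)n}\ll q^{3-2(2\sigma_0-\delta)}.\qquad\square$$

\subsection{Stopping at the first collision, proof of Theorem \ref{main}}
Let $q\in\mathcal P$. Follow the suffixes $\gamma_1,\gamma_2,\dots$ of a long word $\gamma$. Stop at the first integer $j\ge1$ such that $\gamma_j\in C_j(q)$ or $j=n_q$. Let $Y_j\subset S_j$ be the set of words at which we stop at time $j$. The union $Z$ of the $Y_j$ is a partition, and it has two properties.

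First, by (\ref{collisions}),
$$\#Y_j\ll e^{4\delta j/3}q^{\epsilon-1}.$$
For $j=n_q$ this holds trivially, because $e^{\delta j/3}\ge q/2$.

Second, {\it each residue class mod $q$ contains $O(\log q)$ words of $Y_j$}. Indeed, let $j\ge2$ and $\gamma\in Y_j$. Then $\gamma=\pi\gamma_{j-1}$, where $\pi$ is one of $O(1)$ words and $\gamma_{j-1}\notin C_{j-1}(q)$. Once $\pi$ and the class of $\gamma_{j-1}$ are given, the residue of $\gamma$ determines $\gamma$. For $j=1$ there are only $O(1)$ words.

Put $\theta=1-\sigma_0/\delta\in(0,1/2)$. For $s\in\mathbb D$, (\ref{norms}) gives
$$\|\lt_{Y_j,s}\|\ll e^{\delta j(\theta+1/3)}q^{\epsilon-1},\qquad
\|\lt_{Y_j,s}\|_{HS}^2\ll e^{\delta j(2\theta-2/3)}q^{2+2\epsilon}.$$
Define $j_0$ by $e^{\delta j_0(\theta+1/3)}=q^{1-2\epsilon}$, so that $j_0<n_q$. Put
$$E_s=\sum_{j<j_0}\lt_{Y_j,s},\qquad M_s=\sum_{j_0\le j\le n_q}\lt_{Y_j,s}.$$
Then $\|E_s\|\ll q^{-\epsilon}$ on $\mathbb D$, and $\|M_{s_0}\|\ll e^{(\delta-2)j_0}$. So Lemma \ref{jensen} applies for large $q$.

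The sum $M_s$ has $O(\log q)$ terms, and the bound for their Hilbert--Schmidt norms is largest at one of the two ends. At $j=n_q$ we have $e^{\delta j}\asymp q^3$, which gives the exponent $6\theta$. At $j=j_0$ the exponent is, up to $O(\epsilon)$,
$$2+\frac{2\theta-2/3}{\theta+1/3}=\frac{12\theta}{1+3\theta}.$$
Hence
$$\M_q(\sigma)\ll q^{\max\left(6\theta,\ 12\theta/(1+3\theta)\right)+O(\epsilon)}.$$
The maximum equals $\mu(\sigma_0)$, and we let $\sigma_0$ tend to $\sigma$. $\square$

\subsection{Proof of Corollary \ref{coro}}
We use multiplicities as in \cite{SX,Gamburd}. For large $q$, the zeta function of $X_q$ is the product over the irreducible representations $\rho$ of $SL_2(\F_q)$ of the twisted determinants $\det(I-\lt_s)$, raised to the power $\dim\rho$. The trivial representation gives the zeta function of $X$. Every other one has $\dim\rho\ge(q-1)/2$. So the non-trivial twisted determinants have altogether $O(q^{\mu(\sigma)-1+\epsilon})$ zeros in $\Re(s)\ge\sigma$. If $\sigma>8\delta/9$, then $\mu(\sigma)<1$, and (2) follows.

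The permutation representation attached to $\Gamma_1(q)$ is the one on $\F_q^2\setminus\{0\}$. It contains each irreducible representation at most twice. The number of resonances in (1) is therefore $O(1+q^{\mu(\sigma)-1+\epsilon})$. With $\theta=1-\sigma/\delta$, we have $6\theta\le1+4\theta$. We also have $12\theta/(1+3\theta)\le1+4\theta$, because $12\theta^2-5\theta+1>0$. Thus $\mu(\sigma)-1\le4\theta$. $\square$

\subsection{Final remarks}
Among $N\le q^3$ words, the sieve shows that a proportion at most $(N/q^3)^{1/3}q^\epsilon$ collide, whereas a random map would give $N/q^3$. The stopping argument yields (\ref{SXbound}) at $\sigma=(1-\theta)\delta$ as soon as this proportion is at most $(N/q^3)^{1-2\theta}q^\epsilon$. This is why the method stops at $\theta=1/3$. Replacing the exponent $1/3$ by $2/3$ would give (\ref{SXbound}) for $X_q$ in the full range, and $5\delta/6$ in place of $8\delta/9$. We do not know how to do this.

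\section{Appendix: an estimate of Dolgopyat type}

The first lemma follows the method of Dyatlov and Jin \cite{DJ}. Their regularity assumption is replaced by a condition at a single scale. This condition forces branching at more than half of all scales.

\begin{lem}\label{dolgo}
Let $g>\delta/2$. There is $c_0>0$ such that the following holds for all large $\xi$. Let $x,y$ be independent, finitely supported random points of $\Lambda$, lying in two fixed distinct intervals $I_{\mathsf a}$ and $I_{\mathsf b}$. Suppose that each of them falls in any given interval of length $1/\xi$ with probability at most $\xi^{-g}$. Then, for $|f_1|,|f_2|\le1$,
$$\big|\E f_1(x)f_2(y)\,|x-y|^{2\ii\xi}\big|\le\xi^{-c_0}.$$
\end{lem}
\noindent{\it Proof.} Fix $1/2<b<g/\delta$. Then fix $D$ large and $p$ small, in this order. Cells of level $jD$ are said to be of {\it generation} $j$, and generation $0$ is the whole interval. Each cell has $O(e^{\delta D})$ children. Call a cell {\it split} if none of its children has conditional probability greater than $1-p$. Put $m=\lfloor D^{-1}\log\xi\rfloor$.

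Cells of generation $m$ with probability less than $\xi^{-2}$ have total probability $O(\xi^{-1})$. The ancestry of any other cell contains at most $2\log\xi/\log(1/p)$ steps of conditional probability less than $p$. At every other step from an unsplit cell, the child is determined. So the number of these cells that have at most $bm$ split ancestors is at most
$$2^m(Ce^{\delta D})^{bm+2\log\xi/\log(1/p)}\le\xi^{g-c'}$$
for some $c'>0$. Each has probability $O(\xi^{-g})$. With an error $O(\xi^{-c'}+\xi^{-1})$, we may therefore assume that $f_1$ and $f_2$ are supported on points with more than $bm$ split ancestors in generations below $m$.

Let $G$ be a large integer and let $0\le o<G$. We apply Lemma \ref{butterfly} to $\Phi=2\log|x-y|$, with marked points in $\Lambda$ and with the generations
$$j_l=o+lG,\qquad i_l=m+2+G-j_l,\qquad0\le l\le\ell_o,$$
where $\ell_o$ is maximal subject to $i_{\ell_o}\ge0$. To do so, we first restrict $x$ and $y$ to cells of generation less than $G$, in $O_G(1)$ ways. We can take $\varkappa=e^{-GD}$.

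Give each state its probability as weight. Then every block has norm at most $1$. A block is indexed by two cells $I,J$ whose generations add up to $m+2$. The fourth power of its norm is at most
$$\E\cos\xi\big(\Phi(x,y)-\Phi(x',y)-\Phi(x,y')+\Phi(x',y')\big),$$
where $x,x'$ and $y,y'$ are the marked points of independent random subcells of $I$ and $J$. Suppose that $I$ and $J$ are both split. With probability at least $p^2$, the points $x,x'$ lie in different children of $I$ and the points $y,y'$ in different children of $J$. Since $\partial_x\partial_y\Phi\asymp1$, the argument of the cosine then has modulus between $C^{-1}e^{-4D}$ and $Ce^{-D}\le1$. So the block has norm at most $e^{-c_2}$, where $c_2>0$ does not depend on $G$.

In all cases the norm of the block is at most $\exp(-c_2(\one_{I\text{ split}}+\one_{J\text{ split}}-1))$. Let $s_o(x)$ and $s_o(y)$ count the split cells among those that index the $\ell_o$ blocks met by $(x,y)$. Multiplying each block by the inverse of its bound, we obtain, for all $|f_1|,|f_2|\le1$,
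$$\Big|\E f_1(x)f_2(y)\,e^{\ii\xi\Phi(x,y)}\,e^{c_2(s_o(x)+s_o(y)-\ell_o)}\Big|\ll_G\exp\big(Ce^{-GD}m/G\big).$$

Sort $x$ and $y$ according to the vectors $(s_o)_{0\le o<G}$. This produces $m^{O(G)}$ pairs of groups. For each pair,
$$\sum_o(s_o(x)+s_o(y)-\ell_o)\ge(2b-1)m-O(G),$$
so some $o$ gives at least $(2b-1)m/G-O(1)$. The result follows once $G$ is so large that $Ce^{-GD}<c_2(2b-1)/2$. $\square$

\begin{lem}\label{equi}
Let $g>\delta/2$ and $0<c<1$. There is an integer $R$ such that the following holds when $P$ is large and $L$ is a sufficiently large multiple of $P$. Let $\pi_1,\dots,\pi_m$, with $m=RL/P$, be independent. Suppose that each is uniformly distributed on a set of at least $e^{gP}$ words of size $\asymp e^{-P}$ with fixed first and last letters. Suppose that the product $\pi_m\cdots\pi_1$ is reduced and lies in $\mathscr W(z)$, where $z\in\I$. Let $E$ be a union of $O(e^{(1-c)L})$ intervals of length $e^{-L}$ that depends only on the $3L/P$ words $\pi_l$ of largest index. Then
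$$\mathbb P\big(\log(\pi_m\cdots\pi_1)'(z)\in E\big)\le e^{-cL/3}.$$
\end{lem}
\noindent{\it Proof.} Fix $\delta/2<g_2<g$, and let $c_0$ be given by Lemma \ref{dolgo} for $g_2$. Take an integer $J\ge2/(cc_0)$ and put $R=3(3J+1)$. Group the factors as
$$\pi_m\cdots\pi_1=\omega_J\,u_J\tilde u_J\,\omega_{J-1}\cdots\omega_1\,u_1\tilde u_1\,\omega_0,$$
where each group has $3L/P$ factors, and so has size at most $e^{-5L/2}$. Condition on all the $\omega_l$. This fixes $E$.

Choose $z_l\in\Lambda\cap I_{\omega_{l-1}}$. Up to a constant and an error $O(e^{-5L/2})$, our random variable is the sum of the $J$ independent variables $\log(\omega_lu_l\tilde u_l)'(z_l)$. By (\ref{mob}), each of these has the form
$$\phi_1(\tilde u_l)+\phi_2(u_l)-2\log|x-y|+O(e^{-5L/2}).$$
Here $x=\tilde u_lz_l$, and $y$ is a point of $\Lambda$ in the cylinder of $(\omega_lu_l)^{-1}$. These two points are independent and lie in distinct intervals $I_{\mathsf a}$, $I_{\mathsf b}$.

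Let $e^{cL/2}\le|\xi|\le e^L$. Knowing $x$ to within $1/|\xi|$ determines the $b=\lfloor\log|\xi|/(P+C)\rfloor-1$ leftmost factors of $\tilde u_l$, up to $O(C^b)$ choices. So $x$ falls in an interval of length $1/|\xi|$ with probability $\ll(Ce^{-gP})^b$. This is at most $|\xi|^{-g_2}$ when $P$ and then $L$ are large. The same holds for $y$. By Lemma \ref{dolgo}, the characteristic function of our variable at $\xi$ is
$$\ll|\xi|^{-c_0J}+|\xi|e^{-5L/2}\ll e^{-L}.$$

The probability of an interval of length $e^{-L}$ is at most a constant times $e^{-L}$ times the integral of the modulus of the characteristic function over $|\xi|\le e^L$. It is therefore $O(e^{(c/2-1)L})$. Hence $E$ has probability $O(e^{-cL/2})$. $\square$

\end{document}
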